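\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,lmodern,enumerate,cite}
\usepackage{microtype}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}{Assertion}

\DeclareMathOperator{\lpt}{lpt}
\DeclareMathOperator{\lct}{lct}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\len}[1]{\lVert#1\rVert}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title{Bounded Fractional Transversals\\ of Longest Paths and Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

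\begin{abstract}
For a graph $G$, let $\lpt^*(G)$ be the least total weight of a non-negative
vertex weighting that gives weight at least $1$ to every longest path,
and let $\lct^*(G)$ be the corresponding parameter for longest cycles.
We show that there is an absolute constant $\theta$ such that
\begin{itemize}
\item $\lpt^*(G)\le\theta$ for every connected graph $G$, and
\item $\lct^*(G)\le\theta$ for every $2$-connected graph $G$.
\end{itemize}
Thus Gallai's question has a positive answer up to a constant factor:
among any $k$ longest paths of a connected graph, at least $k/\theta$ have a common vertex.
Rautenbach and Sereni had observed that $\lpt^*(G)\le\sqrt{n}$ for connected graphs of order $n$,
and the integral parameters are known to be unbounded.
The theorem of Ma and Zhao that connected vertex-transitive graphs
have cycles of linear length is a special case of our second bound.
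\end{abstract}

\section{Introduction}

The longest paths of a connected graph meet pairwise,
and so do the longest cycles of a $2$-connected graph.
Gallai~\cite{ga} asked whether all longest paths of a connected graph have a common vertex.
Walther~\cite{wa} showed that they need not,
and he and Zamfirescu~\cite{za} asked whether a bounded number of vertices always suffices to meet them all.
This too is false, by a recent construction of Wang and Zhao~\cite{wz}.
We show that it becomes true when vertices may be chosen fractionally.

All graphs are finite, and they are simple and undirected except in auxiliary constructions.
The least number of vertices meeting all longest paths of a graph $G$ is denoted by $\lpt(G)$.
Its fractional relaxation $\lpt^*(G)$ is the minimum of $\sum_v f(v)$
over all functions $f\colon V(G)\to[0,1]$
with $\sum_{v\in V(P)}f(v)\ge1$ for every longest path $P$.
The parameters $\lct(G)$ and $\lct^*(G)$ refer to longest cycles in the same way.
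By linear programming duality, $\lpt^*(G)\le\theta$ holds if and only if,
for every probability distribution on the longest paths,
some vertex lies on the random path with probability at least $1/\theta$.

For connected and $2$-connected graphs of order $n$, respectively,
Rautenbach and Sereni~\cite{rs} bounded $\lpt(G)$ by about $n/4$ and $\lct(G)$ by about $n/3$.
Both bounds were lowered to $O(n^{3/4})$ by Long, Milans, and Munaro~\cite{lmm},
to $O(n^{2/3})$ by Kierstead and Ren~\cite{kr},
and to $\sqrt{8n}$ by Norin, Steiner, Thomass\'e, and Wollan~\cite{nstw}.
In the graphs of Wang and Zhao both parameters are $\Omega(\log n)$.
The fractional problem appears in~\cite{rs}, with the bound $\lpt^*(G)\le\sqrt n$.
It contains the problem of long cycles in vertex-transitive graphs,
because such a graph has a longest cycle of length exactly $n/\lct^*(G)$.
There, a line of work that began with Babai~\cite{ba} and includes~\cite{nstw,bcps,lm}
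led to the linear bound of Ma and Zhao~\cite{mz},
whose proof relies on a structure theorem for vertex-transitive graphs.

We prove that $\lpt^*$ and $\lct^*$ are bounded by an absolute constant
on all connected and all $2$-connected graphs, respectively (Theorem~\ref{thm:main}).
For cycles, this follows from a statement that does not mention longest cycles (Theorem~\ref{thm:cycles}):
if a random member of a pairwise intersecting family of cycles
contains each vertex with probability at most $\epsilon$,
then the graph has a cycle that is longer than the average member by a factor $\Omega(1/\epsilon)$.
The constants that we obtain are very large.

The proof starts from many disjoint subpaths of the given paths or cycles,
and it must put a constant fraction of their total length on one cycle.
The paths that should connect these subpaths may be forced to cross them and each other.
We first overcome this when the subpaths end on large walls,
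which can be used to reconnect paths (Proposition~\ref{prop:walls}).
We then reduce the general case to this one (Proposition~\ref{prop:chains}).
Where walls are scarce we find regular minors of large degree,
and in these the subpaths can be concatenated without crossings.

\section{Results}

We begin with terminology and with the results that we quote.
\emph{Disjoint} means vertex-disjoint, and a path is \emph{trivial} if it has one vertex.
The total number of edges in a family $\cF$ of paths is denoted by $\len{\cF}$.
For a vertex set $U$, let $\delta(U)$ be the set of edges with exactly one end in $U$.
The set $U$ \emph{splits} a vertex set or subgraph that has vertices both inside and outside $U$.
A \emph{capacity} is a non-negative function $c$ on the edges.
We write $c(U)$ for the total capacity of $\delta(U)$,
and we call $\max_v c(\{v\})$ the \emph{load} of $c$.

A \emph{wall of size $h$} is a subdivision of the usual brick wall
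with $h$ disjoint horizontal paths, its \emph{rows},
and $h$ disjoint vertical paths, its \emph{columns}.
It is $2$-connected and has maximum degree $3$, and every row meets every column.
A \emph{subwall} is a wall formed by consecutive rows and consecutive columns.
We need two simple properties.
\begin{enumerate}[(W1)]
\item For all $h$ and $n$, every sufficiently large wall $W$ has $n$ subwalls of size $h$,
no two meeting the same row of $W$,
such that deleting any of them leaves a connected graph containing the left ends of all rows of $W$.
\item Every non-crossing pairing of some of the left ends of the rows of a wall
can be realized by disjoint paths in the wall.
\end{enumerate}
For (W1), place the subwalls one above the other, with margins around them.
For (W2), join each pair along its two rows and one column,
giving inner pairs columns further to the left.

We use the following five theorems.
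\begin{enumerate}[(A)]
\item (West and Wu~\cite{ww}.)
If $\abs{\delta(U)}\ge10K$ for every $U$ that splits a vertex set $S$,
then there are edge-disjoint paths with ends in $S$ that,
when each is replaced by an edge between its ends,
form $K$ edge-disjoint connected graphs with vertex set $S$.
\item (Gallai~\cite{ga2}.)
The maximum number of disjoint non-trivial paths with both ends in a vertex set $S$ of a graph $J$
is the minimum over $Y\subseteq V(J)$ of $\abs Y+\sum_F\lfloor\abs{S\cap V(F)}/2\rfloor$,
where $F$ ranges over the components of $J-Y$.
\item (The grid theorem for tangles; Robertson, Seymour, and Thomas~\cite{rst}.)
For every $h$ there is a $w\ge h$ such that,
for every tangle of order $w$ in a graph $J$,
there is a wall of size $h$ in $J$ with the following property:
if $\abs Y<h$, then the component of $J-Y$ to which the tangle points contains a row of the wall.
\item (Janzer and Sudakov~\cite{js}.)
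For every $k$ there is a $C_k$ such that every graph with maximum degree at most $\Delta$, where $\Delta\ge4$,
and average degree at least $C_k\log\log\Delta$ has a $k$-regular subgraph.
\item (The bound on important cuts; see~\cite[Chapter 8]{cy}.)
Let $v$ and $z$ be distinct vertices of a multigraph.
Among the connected vertex sets $U$ with $v\in U$, $z\notin U$, and $\abs{\delta(U)}\le p$,
at most $4^p$ are maximal under inclusion.
\end{enumerate}

Let $\cA$ be a family of disjoint non-empty vertex sets.
A \emph{$K$-connector} of $\cA$ is a family of disjoint paths,
each joining two different members of $\cA$ and having no inner vertex in any member,
that form $K$ edge-disjoint spanning trees when viewed as edges on the vertex set $\cA$.
We say that $\cA$ is \emph{$\lambda$-tied} by a capacity $c$
if $c(U)\ge\lambda$ for every $U$ that splits $\bigcup\cA$ but splits no member of $\cA$.
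Our first lemma combines (A) with iterative rounding,
as developed in~\cite{ja,lnss,lv}.

\begin{lemma}\label{lem:connector}
If $\cA$ is $200K$-tied by a capacity of load at most $1$, then $\cA$ has a $K$-connector.
\end{lemma}
\begin{proof}
For each $A\in\cA$, add a vertex $z_A$ and join it to all vertices of $A$ by edges of capacity $1$.
Let $S$ be the set of new vertices.
Moving a vertex of $A$ to the side of $z_A$ does not increase the capacity of a cut,
so every cut that splits $S$ has capacity at least $200K$.

We maintain disjoint sets $I$ and $E'$ of chosen and undecided edges,
and a set $B$ of old vertices.
No edge of $I$ has an end in $B$,
every old vertex outside $B$ is incident with at most three edges of $I\cup E'$,
and the following system has a solution $y\in[0,1]^{E'}$:
\[
\sum_{e\in E'\cap\delta(U)}y_e\ge10K-\abs{I\cap\delta(U)}\quad\text{if $U$ splits $S$},
\qquad
\sum_{e\in E'\cap\delta(\{v\})}y_e\le\frac1{10}\quad\text{if $v\in B$}.
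\]
Initially $I$ is empty, $E'$ contains all edges, $B$ contains all old vertices,
and the capacity divided by $20$ is a solution.
While $E'\ne\emptyset$, take an extreme solution $y$ and do one of the following:
discard an edge with $y_e=0$,
move an edge with $y_e>1/10$ to $I$,
or remove from $B$ a vertex incident with at most three edges of $E'$.
Each step preserves the invariants.

Suppose that no step is possible.
The right-hand sides of the cut constraints form a skew-supermodular function.
Hence, by the standard uncrossing lemma~\cite{ja,lnss},
there are a laminar family $\cL$ of tight sets and a set $B'\subseteq B$
whose constraints are linearly independent, with $\abs{E'}=\abs\cL+\abs{B'}$.
Let every edge of $E'$ give one token to each of its ends.
A vertex of $B'$ receives at least four tokens and keeps two.
Every other token is passed to the smallest member of $\cL$ containing its vertex, if there is one.
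A minimal member of $\cL$ has at least ten edges of $E'$ leaving it, so it receives at least five tokens.
If a member $U$ has exactly one child $U'$, then at least two ends of edges of $E'$ lie in $U\setminus U'$:
with none the two constraints would be dependent, and with one some $y_e$ would be an integer.
Thus $U$ receives at least two tokens.
There are fewer members with several children than minimal members, unless $\cL$ is empty.
In either case there are more than $2\abs\cL+2\abs{B'}$ tokens, which is a contradiction.

When $E'$ is empty, we apply (A) to $I$,
cut the paths at their inner vertices in $S$, and retain $K$ spanning trees.
Old vertices have degree at most $3$ in $I$, so the paths become disjoint when $S$ is deleted.
Suppose that one of them has an inner vertex $v$ in a member $A$ of $\cA$.
Deleting the corresponding edge divides its tree into two parts,
and one of the two subpaths starting at $v$ joins $A$ to the part that does not contain $A$.
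We replace the path by this subpath and repeat as long as possible.
\end{proof}

\noindent A \emph{link} of a family $\cQ$ of paths is a non-trivial path
that has its ends, but no other vertex and no edge, in $\bigcup\cQ$.
The next lemma collects half of the length of the links, however unequal their lengths are.

\begin{lemma}\label{lem:flow}
Let $\cQ$ be a family of disjoint directed paths, possibly trivial,
and let $\cL$ be a family of disjoint links of $\cQ$.
Suppose that $\bigcup\cQ\cup\bigcup\cL$ is acyclic for every choice of directions for the links.
Then, for some such choice, it contains disjoint directed paths of total length at least $\len\cL/2$,
each leading from the first vertex of a member of $\cQ$ to the last vertex of a member of $\cQ$.
\end{lemma}
\begin{proof}
Along each member of $\cQ$, pair the first end of a link with the second, the third with the fourth, and so on.
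These pairs and the links form two matchings, and the union of two matchings is bipartite.
So we can direct the links in such a way that every pair consists of a head and a tail.
Send flow $1/2$ along every link, and feed flow $1/2$ into the first vertex of every member of $\cQ$.
By conservation, the flow along the members of $\cQ$ takes only the values $0$, $1/2$, and $1$,
and at most one unit passes through any vertex.
The polytope of flows with unit vertex capacities is integral,
so some integral flow uses at least $\len\cL/2$ edges.
It contains no cycle, and hence it consists of the desired paths.
\end{proof}

\noindent We also need the following observation on Euler tours, which goes back to Kotzig~\cite{ko}.

\begin{lemma}\label{lem:euler}
Let $v$ be a vertex of a connected multigraph with even degrees,
and let the ends of the edges at $v$ be linearly ordered.
They have a non-crossing pairing such that the multigraph stays connected
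when $v$ is replaced by one vertex of degree $2$ for each pair.
\end{lemma}
\begin{proof}
We may subdivide all loops.
Let $e_1,e_2,e_3$ be consecutive edges at $v$.
The component of the multigraph minus $v$ that $e_2$ enters has an even number of edges to $v$,
so it has another such edge $e$.
Detach $e_1$ and $e_2$ from $v$ if $e\ne e_1$, and detach $e_2$ and $e_3$ otherwise.
This preserves connectivity, and we repeat until $v$ has degree $2$.
\end{proof}

\noindent We now show how to separate a connector from a family of long paths that crosses it.
The parity argument in the proof is modelled on the theorems of
Thomason~\cite{tho} and Thomassen~\cite{th} on second Hamiltonian cycles.

\begin{lemma}\label{lem:uncross}
Let $\cA$ be a family of at least two disjoint sets of vertices of degree $1$,
and let $\cF$ be a family of disjoint paths with all ends in $\bigcup\cA$.
If $\cA$ has a $4$-connector,
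then there is a family $\cF'$ of disjoint paths with all ends in $\bigcup\cA$
that is disjoint from some $2$-connector of $\cA$ and satisfies $\len{\cF'}\ge\len\cF/100$.
\end{lemma}
\begin{proof}
Choose a $4$-connector $\cQ$ with as few edges outside $\bigcup\cF$ as possible,
and colour its four trees.
We note that
\begin{equation}\label{e:unique}
\text{no other $4$-connector in $\textstyle\bigcup\cQ\cup\bigcup\cF$ has the same set of ends as $\cQ$.}
\end{equation}
Otherwise the symmetric difference of the two would contain a cycle,
hence an edge outside the forest $\bigcup\cF$, and the other connector would be a better choice.

Add to $\cQ$, as trivial paths, the ends of $\cF$ that it misses.
The edges of $\cF$ outside $\bigcup\cQ$ are partitioned into links.
By taking alternate links along each member of $\cF$,
we obtain a family $\cL$ of disjoint links containing at least half of these edges.
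By~\eqref{e:unique}, no link has both ends on the same member of $\cQ$.

We claim that every non-empty $\cL'\subseteq\cL$ contains a link both of whose ends are \emph{extreme},
that is, first or last among the ends of $\cL'$ on their member of $\cQ$.
Suppose that this fails, and let $\cJ\ne\emptyset$ consist of the members of $\cQ$ with at least three ends of $\cL'$.
Each $Q\in\cJ$ has two \emph{tails}, which run from the ends of $Q$ to the nearest ends of $\cL'$.
Deleting their vertices leaves the \emph{middle} of $Q$.
Every tail has two \emph{routes} to a middle.
One is the next edge of $Q$.
The other is the link at the end of the tail, whose other end is not extreme.
An \emph{assignment} chooses one route for every tail so that every middle is reached exactly twice.
Given an assignment, we join the two routes inside each middle,
give the new path the colour of that middle, and keep the coloured paths outside $\cJ$.
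The resulting paths are disjoint and have the same set of ends as before.

Fix $A_0\in\cA$, let $\mathbf e_A$ be the unit vectors of $\mathbb F_2^{\cA\setminus\{A_0\}}$,
and put $\mathbf e_{A_0}=0$.
To a path of colour $i$ between $A$ and $A'$,
assign the vector that has $\mathbf e_A+\mathbf e_{A'}$ in the $i$th of four blocks and is zero elsewhere.
The paths of each colour form a spanning tree if and only if these vectors have determinant $1$.
Sum this determinant over all assignments, and expand it by linearity in the vector of each middle.
A term of the expansion selects one of the two tails at each middle,
and its value depends only on the selected tails.
Fix these tails and their routes.
The number of ways to route the other $\abs\cJ$ tails bijectively to the middles
is the permanent of an integer matrix whose row sums are all $2$.
Modulo $2$ this is the determinant of a singular matrix.
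Hence the whole sum is $0$.
The assignment that uses no link contributes $1$, so another assignment contributes $1$ as well.
This contradicts~\eqref{e:unique} and proves the claim.

By the claim, we can remove the links of $\cL$ one at a time so that both ends of a link are extreme when it is removed.
Label an end \emph{left} if it is first on its path at that time, and \emph{right} otherwise.
Choose two of the four colours at random,
and choose one of the two labels independently at random for each path of these colours.
Retain a link if each of its ends lies on a trivial path,
or lies on a path of a chosen colour and has the label chosen for that path.
Every link is retained with probability at least $1/24$.
Each chosen path can be directed so that the removal times of the retained links increase along it.
Then no directed cycle can arise, and Lemma~\ref{lem:flow} applies to the chosen and the trivial paths.

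Thus, if $a$ edges of $\cF$ lie in $\bigcup\cQ$,
we find paths of total length at least $(\len\cF-a)/96$ that avoid two of the trees.
Alternatively, one of the four trees has total length at least $a/4$.
One of these two families is a suitable $\cF'$.
\end{proof}

\bigskip

\noindent We proceed to paths that end on walls.
For a vertex set $Z$, a \emph{$Z$-ear} is a non-trivial path that meets $Z$ exactly in its ends.
Let $\cW$ be a family of disjoint walls, and let $Z$ be the set of their vertices.
An \emph{ear system} of $\cW$ is a family of disjoint $Z$-ears no two of which meet the same wall.
It is \emph{simple} if no ear has both ends on the same wall.
The next lemma moves the ends of the ears away from the walls that a connector uses too often.

\begin{lemma}\label{lem:move}
Let $\cW$ be a family of disjoint walls with a $K$-connector $\cN$ and a simple ear system $\cE$.
There are a subfamily $\cW'$, each of whose walls contains fewer than $10K^2$ ends of $\cN$,
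and an ear system $\cE'$ of $\cW'$ with $\len{\cE'}\ge\len\cE/200$.
\end{lemma}
\begin{proof}
Two walls are \emph{neighbours} if a path of $\cN$ joins them; at most $K$ paths do so.
The graph of this relation is a union of $K$ forests,
so we can order the walls in such a way that each has fewer than $2K$ earlier neighbours.
Let $\cW'$ consist of the walls with fewer than $10K$ neighbours, and call the other walls \emph{crowded}.
By Hall's theorem, every crowded wall can be given four later neighbours as \emph{children}
so that no wall has two parents.
Fix a path of $\cN$ from each parent to each of its children.
Call its ends an \emph{exit} of the parent and the \emph{entry} of the child.

A crowded wall $W$ is $2$-connected.
Hence its vertices can be ordered, beginning with the entry if there is one,
so that all initial and all final segments induce connected graphs~\cite{lec}.
Let $D_W$ be the set of vertices after the first exit.
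From each of the three exits in $D_W$, follow the fixed path to the child.
Whenever a crowded wall $W'$ is reached, continue inside $W'-D_{W'}$ to its first exit, and then to the next child.
This gives disjoint paths that end on different walls of $\cW'$.
Let $Z_0$ be the set of their last vertices.

Extend each ear that ends on a crowded wall $W$ inside $W$ until it first meets $D_W$,
and contract $D_W$ to a vertex $d_W$.
Call the vertices $d_W$ and the vertices of the walls of $\cW'$ \emph{terminals}.
The ears now form a family $\cF$ of disjoint paths that meet the terminals exactly in their ends.
A \emph{routing} consists of three directed paths from each $d_W$
that are disjoint except for common first vertices,
have no terminal as an inner vertex, and have $Z_0$ as their set of last vertices.
We have constructed a routing.
Let $\cQ$ be one with as few edges outside $\bigcup\cF$ as possible,
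and add to it, as trivial paths, the ends of $\cF$ that it misses.
As before, there is a family $\cL$ of disjoint links in $\bigcup\cF$
that contains at least half of the edges of $\cF$ outside $\bigcup\cQ$.

Suppose that some choice of directions for the links in $\cL$ creates a directed cycle.
Delete from $\cQ$ the edges of this cycle, and add the links of the cycle with their directions reversed.
Every vertex keeps the difference between its out-degree and its in-degree,
and every vertex is an end of at most one link of $\cL$.
Therefore the result is a routing together with some cycles.
The directed cycle has an edge outside the forest $\bigcup\cF$, and this edge has been deleted.
This contradicts the choice of $\cQ$, so there is no such cycle.

At each $d_W$, independently choose one of its three paths at random as a \emph{spare}.
Retain the links with no end on a spare, where ends at the vertices $d_W$ are allowed.
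Each link is retained with probability at least $1/3$.
Delete the spares, give each of the at most three remaining edges at $d_W$ its own copy of $d_W$,
and regard a copy at the end of a link as a trivial path.
Now apply Lemma~\ref{lem:flow}, identify the copies again, and cut the resulting paths at the terminals.
If $a$ edges of $\cF$ lie in $\bigcup\cQ$,
then for some choice of spares we obtain total length at least $(\len\cF-a)/12$.
For a possibly different choice, the paths of $\cQ$ other than the spares have total length at least $2a/3$.
In one of these ways we obtain paths of total length at least $\len\cF/14$,
each joining two distinct terminals,
that meet each other only in terminals and meet the spares only in vertices $d_W$.

Extend each of these paths that ends at a vertex $d_W$ through $D_W$ and along the spare of $d_W$.
It becomes an ear of $\cW'$.
At most three of the ears use a given $d_W$, and at most four reach a given wall of $\cW'$.
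So each ear conflicts in one of these ways with at most ten others,
and some ear system among them has at least $1/11$ of their total length.
\end{proof}

\noindent A family of disjoint walls is \emph{$\Lambda$-joined}
if there is a capacity $c$ of load at most $12$, with $c\ge1$ on the edges of the walls,
such that, whenever $c(U)<\Lambda$,
the rows of the walls that $U$ does not split lie all inside $U$ or all outside $U$.

\begin{proposition}\label{prop:walls}
There are absolute constants $h\ge\Lambda$ and $\gamma_1>0$ with the following property.
If $\cE$ is a non-empty ear system of a $\Lambda$-joined family of walls of size $h$ in a graph $G$,
then $G$ has a cycle of length at least $\gamma_1\len\cE$.
\end{proposition}
\begin{proof}
Let $\lambda=4000$, $K=2\lambda$, and $\Lambda=2400K$.
To \emph{shrink} a wall $W$, we replace it by two of the subwalls given by (W1).
We choose them to avoid the ends of the ear that meets $W$, if there is one,
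and at most $10K^2$ further prescribed vertices.
The rest of $W$ is its \emph{rim}.
Contracting the two subwalls leaves $W$ $2$-connected.
Thus, by Menger's theorem, the at most two ends of the ear on $W$ can be extended disjointly to different subwalls.
Shrinking all walls therefore turns an ear system into a simple one that is at least as long.
We take $h$ so large that, after $K+1$ shrinkings, the walls still have size at least $\Lambda$
and satisfy (W1) for two subwalls of size $\lambda$.

Shrink all walls once, and then perform $K$ rounds.
Let $c$ be the capacity that shows the original walls to be $\Lambda$-joined.
If $c(U)<\Lambda$, then every current wall meets a row of an original wall that $U$ does not split.
Hence the current walls are $\Lambda$-tied by $c$.
In round $j$, Lemma~\ref{lem:connector}, applied to $c/12$, gives a $K$-connector $\cN_j$ of the current walls.
We apply Lemma~\ref{lem:move}, discard the walls outside $\cW'$,
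and shrink those in $\cW'$ while avoiding the ends of $\cN_j$.
Let $R_j$ be the union of the discarded walls and the rims of this round,
and let $B_{j,i}$ be the union of $R_j$ and the $i$th tree of $\cN_j$.
The graphs $R_j$ are disjoint.
Each $B_{j,i}$ is connected and avoids the walls that remain after round $j$.
After the last round, we have a simple ear system of total length at least $200^{-K}\len\cE$.

In each remaining wall $W$, use (W1) to choose a subwall $X$ of size $\lambda$ that contains no end of an ear.
Call the left ends of the rows of $X$ its \emph{pins}.
The \emph{ray} of a pin is the path from it to the left end of its row in the original wall.
The rays are disjoint and meet the chosen subwalls only in their own pins.
By (W1), every ray meets every $R_j$.
Let $G^*$ arise from $G$ by deleting all vertices of the subwalls $X$ other than pins,
and all edges at pins other than those on the rays.
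By extending the ears inside the graphs $W-X$, we make them end at pins.

Define a capacity $c^*$ on $G^*$ by giving $1$ to each edge of an original wall
and adding $1/K$ for each path of $\cN_1,\ldots,\cN_K$ that contains an edge.
Its load is at most $5$.
If $c^*(U)<\lambda$, then $\delta(U)$ contains edges of fewer than $\lambda$ of the graphs $R_j$
and of fewer than $\lambda K$ of the trees.
Since $2\lambda K=K^2$, some $B_{j,i}$ is not split by $U$.
Each $X$ also has a ray that is not split, and hence a pin on the same side as $B_{j,i}$.
So the sets of pins of the subwalls $X$ are $\lambda$-tied by $c^*$.
By Lemma~\ref{lem:connector}, they have a $4$-connector in $G^*$.

Lemma~\ref{lem:uncross} now gives a $2$-connector
and a family $\cF'$ of non-trivial paths between pins that avoids it,
with $\len{\cF'}\ge200^{-K}\len\cE/100$.
View all these paths as edges between the subwalls $X$.
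Take $\cF'$, the first tree, and a subset of the second tree that makes all degrees even.
This multigraph is connected.
We apply Lemma~\ref{lem:euler} at each of its vertices and realize the pairings by (W2).
The result is a cycle of $G$ that contains all paths of $\cF'$.
\end{proof}

\bigskip

\noindent The next two lemmas will supply walls and regular minors.

\begin{lemma}\label{lem:wall}
For every $h'$ there is a $w$ such that, for every graph $J$, every $X\subseteq V(J)$, and every $\xi\in(0,1)$,
one of the following holds.
\begin{enumerate}[(a)]
\item The graph $J$ contains a wall of size $h'$ and $h'$ disjoint paths to $X$ that start on different rows of this wall.
\item There is a set $Y$ of at most $\xi\abs X$ vertices such that
every component of $J-Y$ contains at most $3w/\xi$ vertices of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w$ be given by (C) for $h'$, and let $m=3w/\xi$.
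As long as some component $J'$ contains $n'>m$ vertices of $X$,
try to delete fewer than $w$ vertices so that every component of the rest of $J'$ contains at most $2n'/3$ of them.
If this is impossible, then the components with more than $2n'/3$ vertices of $X$ define a tangle of order $w$ in $J'$.
Take the wall given by (C) and one vertex on each of its rows.
No set of fewer than $h'$ vertices separates these vertices from $X$, so Menger's theorem gives (a).
Otherwise the process ends.
For each $i\ge0$, the components treated with $(3/2)^im<n'\le(3/2)^{i+1}m$ are disjoint.
Hence there are at most $3\abs X/m$ steps, and (b) holds.
\end{proof}

\noindent The contraction of stars in the following proof is due to
Czygrinow, Ha\'n\'ckowiak, and Wawrzyniak~\cite{chw}.

\begin{lemma}\label{lem:minor}
For all $D\ge2$, $k$, and $\gamma>0$, there is an $s$ such that every graph $\Gamma$ of maximum degree at most $D$
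has a $k$-regular minor whose branch sets have order at most $s$,
or a partition into connected sets of order at most $s$
with at most $\gamma\abs{V(\Gamma)}$ edges between different parts.
\end{lemma}
\begin{proof}
Start with the partition into singletons.
Suppose that after $j$ steps all parts are connected and have order at most $s_j=(2D)^{2^j-1}$.
The simple graph obtained by contracting the parts has maximum degree at most $(2D)^{2^j}$.
If it has a $k$-regular subgraph, we stop.
Otherwise, by (D), it is $d_j$-degenerate for $d_j=d(j+1)$, where the integer $d$ depends only on $k$ and $D$.
It is therefore a union of $2d_j$ star forests.
One of them accounts for at least a fraction $1/(2d_j)$ of the edges of $\Gamma$ between different parts.
We merge the parts in each of its stars, which gives parts of order at most $s_j+Ds_j^2\le s_{j+1}$.
Since $\sum_j1/d_j$ diverges,
at most $\gamma\abs{V(\Gamma)}$ edges between parts remain
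after a number of steps that depends only on $D$, $k$, and $\gamma$.
\end{proof}

\noindent We come to the main step.
A \emph{$t$-chain} is a path whose vertex set is partitioned into $2t+1$ consecutive subpaths, its \emph{sections}.
The $(t+1)$st section is its \emph{centre}.

\begin{proposition}\label{prop:chains}
There are absolute constants $t$ and $\gamma_2>0$ with the following property.
Let $G$ contain a family of at least $t$ disjoint $t$-chains, whose centres have $M$ vertices in total.
Let $x$ be a capacity on $G$ of load at most $1$
such that $x(U)\ge200t$ whenever $U$ contains one section and avoids another.
Then $G$ has a cycle of length at least $\gamma_2M$.
\end{proposition}
\begin{proof}
Let $h$ and $\Lambda$ be as in Proposition~\ref{prop:walls}.
Choose $h'$ so that walls of size $h'$ satisfy (W1) for $1400$ subwalls of size $h$,
and let $w$ be given by Lemma~\ref{lem:wall}.
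Put
\[
\kappa=2\Lambda+150w,\quad t=7\kappa,\quad b=2+2t\kappa4^{t\kappa},\quad
D=bt\kappa,\quad\gamma=\frac1{100D},\quad r=1600t.
\]
Let $k$ be sufficiently large in terms of these numbers,
let $s$ be given by Lemma~\ref{lem:minor}, and finally let $R$ be sufficiently large.
All of these are absolute constants, and so are the constants implicit in $\Omega(M)$ below.

\bigskip

\noindent We first pass to a subgraph of bounded degree.
For $1\le i\le t$, let $\cA_i$ consist of the $i$th and the $(t+1+i)$th sections of all chains.
By Lemma~\ref{lem:connector}, it has a $t$-connector.
Let $T_{i,j}$ be the union of the sections in $\cA_i$ and the $j$th tree of this connector.
Each $T_{i,j}$ is connected and meets every chain on both sides of its centre.
Let $H$ be the union of the chains and all $T_{i,j}$.
Define a capacity $c$ by giving $1$ to each edge of a chain
and adding $1/t$ for each path of the $t$ connectors that contains an edge.
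Then $H$ is connected, $c$ has load at most $4$, and $H$ has maximum degree at most $4t$.
From now on we work in $H$.
If $c(U)<\lambda$, then $U$ splits fewer than $2\lambda t$ of the $t^2$ graphs $T_{i,j}$.

Fix a set $X_0$ of $t$ vertices on different chains.
Call a set $U$ \emph{thin} if $c(U)+\abs{U\cap X_0}<\kappa$,
and call a set or subgraph \emph{big} if no thin set contains it.
Singletons and components of thin sets are thin,
and fewer than $t\kappa$ edges leave a thin set.
In particular, a thin set meets fewer than $t\kappa$ members of any family of disjoint connected big sets.

\begin{assertion}\label{a:thin}
If $c(U)<\kappa/2$, then $U$ or its complement is thin.
The union of any three thin sets avoids some $T_{i,j}$.
\end{assertion}
If $c(U)<\kappa/2$, then some $T_{i,j}$ is not split, and we may assume that it lies outside $U$.
Every vertex of $U\cap X_0$ then lies on a split chain, so $\abs{U\cap X_0}\le c(U)$ and $U$ is thin.
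If a set $U$ contains some $T_{i,j}$, then every vertex of $X_0$ lies in $U$ or on a split chain, so $U$ is not thin.
Hence a thin set meets fewer than $2\kappa t$ of the graphs $T_{i,j}$.
Since $6\kappa t<t^2$, the assertion follows.

\bigskip

\noindent In particular, every chain is big.
Cut minimal big initial subpaths off each chain as long as possible, and append what is left to the last one.
Each resulting subpath has at least two vertices and is covered by three connected thin sets.
Call those that meet a centre \emph{strands}.
Their total length is at least $M/2$.
By Assertion~\ref{a:thin}, a strand $\sigma$ avoids some $T_{i,j}$,
which then meets the chain of $\sigma$ on both sides of $\sigma$.
Therefore $\sigma$ lies on a cycle $C_\sigma$.

Take a family of disjoint big paths of maximum cardinality,
and extend it to a partition of $V(H)$ into connected sets, each containing one of the paths.
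Call these sets \emph{cells}, and let $\Gamma$ be the simple graph obtained by contracting them.
There are at most as many strands as cells.
Thus we may assume that there are at least $R$ cells, since otherwise some $C_\sigma$ has length $\Omega(M)$.

\begin{assertion}\label{a:cells}
Every cell is covered by at most $b$ connected thin sets and meets at most $D$ strands,
and $\Gamma$ has maximum degree at most $D$.
\end{assertion}
Let $P$ be a minimal big path in a cell $A$.
It is covered by two connected thin sets $U_1$ and $U_2$.
A component of $H[A]-V(P)$ that is not contained in $U_1\cup U_2$
contains the outer end of an edge leaving $U_1$ or $U_2$.
So there are at most $2t\kappa$ such components.
None of them contains a big path, by the maximality of the number of cells.
Hence each of them is covered by the connected thin sets that contain a fixed one of its vertices.
Replace every edge $e$ by $tc(e)$ parallel edges, and join a new vertex $z$ to each vertex of $X_0$ by $t$ edges.
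Now (E) shows that $4^{t\kappa}$ of these thin sets suffice, which gives the first statement.
Every strand that meets $A$, and every cell adjacent to $A$,
contains the outer end of an edge leaving one of the covering sets.
This gives the other two.

\bigskip

\noindent Next we locate walls and regular minors.
An \emph{anchored wall} in a set of cells consists of a wall of size $h'$
and $h'$ disjoint paths that start on its different rows and end in different cells,
all contained in the union of this set of cells.

\begin{assertion}\label{a:joined}
Given anchored walls in pairwise disjoint sets of cells, choose a subwall of size $h$ in each.
These subwalls are $\Lambda$-joined.
\end{assertion}
In the cell where one of the $h'$ paths ends,
take a tree of maximum degree at most $3$ that contains this end and a big path.
Add to $c$ the indicator functions of the edge sets of all the walls, paths, and trees.
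The resulting capacity $c'$ has load at most $4+3+2+3=12$.
Let $c'(U)<\Lambda$.
By Assertion~\ref{a:thin}, we may assume that $U$ is thin.
Since $h\ge\Lambda$, each chosen subwall meets a row of its wall
such that $U$ splits neither this row, nor its path, nor its tree.
Their union is connected and big, so it lies outside $U$.
The subwall also has a column that is not split.
Therefore all its rows that are not split lie outside $U$, as required.

\bigskip

\noindent A \emph{gadget of type I} is a connected set of at most $s$ cells that contains an anchored wall.
A \emph{gadget of type II} is a $k$-regular minor of $\Gamma$ whose branch sets have at most $s$ cells.
Fix a maximal family of gadgets no two of which share a cell, and call the cells that it does not use \emph{free}.
Its gadgets of type I and the branch sets of its gadgets of type II are the \emph{units} of types I and II, respectively.
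Two units of type II are \emph{neighbours} if they are adjacent in their $k$-regular minor.

\begin{assertion}\label{a:expand}
Every set $F$ of free cells is left by at least $\gamma\abs F$ edges of $\Gamma$.
\end{assertion}
Suppose that $F$ is a counterexample.
As $\Gamma[F]$ contains no gadget, Lemma~\ref{lem:minor} gives a partition of $F$.
One of its parts, say $A$ with $n$ cells, is left by at most $3\gamma n$ edges of $\Gamma$.
Either some edge leaves $A$ or $n\ge R$, so $n\ge1/(3\gamma)\ge120w$.
Let $J$ be the subgraph of $H$ induced by the cells of $A$.
Apply Lemma~\ref{lem:wall} to $J$ with $\xi=1/10$ and with one vertex from each cell.
Since $A$ is not a gadget, we obtain a set $Y$ with $\abs Y\le n/10$
such that every component of $J-Y$ contains at most $30w$ whole cells.

Let $\Theta$ be the union of at most $3\gamma nb$ thin sets
that cover the cells of $A$ adjacent to cells outside $A$.
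Then $c(\Theta)\le n/10$, and $\Theta$ meets at most $n/10$ cells.
So at least $n/2$ cells of $A$ avoid $Y\cup\Theta$,
and at least $n/(60w)\ge2$ components of $J-Y-\Theta$ contain a whole cell.
By Assertion~\ref{a:thin}, each of these components is left by edges of total capacity at least $\kappa/2$.
All these edges lead to $Y\cup\Theta$.
Hence $\kappa n/(120w)\le4\abs Y+c(\Theta)\le n$, contrary to the choice of $\kappa$.

\bigskip

\noindent We now connect strands to the gadgets.
The \emph{distance} between two subsets of $V(H)$ is the least distance in $\Gamma$ between cells that meet them.
By Assertion~\ref{a:cells}, each strand is within distance $R$ of a bounded number of others.
Hence there is a family $\Sigma$ of strands at pairwise distance at least $R$ with $\len\Sigma=\Omega(M)$.
A unit \emph{survives} if none of its cells meets a strand of $\Sigma$.
A strand meets at most $3t\kappa$ cells,
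so every surviving unit of type II has at least $k/2$ surviving neighbours.
If there are $N$ cells, then $\abs\Sigma\le3N/R$,
while at least $\gamma N/(2D)$ cells lie in units by Assertion~\ref{a:expand}.
As $N\ge R$ and $R$ is large, at least two units survive.

For each pair of surviving neighbours, fix an edge of $H$ between them.
In each surviving unit of type II, fix a minimal tree that contains the ends of the fixed edges in this unit.
In each surviving unit of type I, fix a subwall of size $h$ of an anchored wall.
Let $Z$ be the set of vertices of these trees and subwalls.
The strands of $\Sigma$ avoid $Z$.

\begin{assertion}\label{a:ears}
There are disjoint $Z$-ears of total length at least $\len\Sigma/3$,
each containing a subpath of its own strand of $\Sigma$.
\end{assertion}
Let $\sigma\in\Sigma$ and $y\in V(H)$.
Some surviving unit avoids $y$, and the component $U$ of $H-y$ that contains it has $c(U)\le4$.
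Both this unit and $C_\sigma$ are big, so $C_\sigma$ meets $U$ by Assertion~\ref{a:thin}.
Thus no vertex separates $C_\sigma$ from $Z$.
If $C_\sigma$ has two vertices in $Z$, then $\sigma$ lies on a $Z$-ear.
Otherwise take two disjoint paths from $C_\sigma$ to $Z$, one of them trivial if $C_\sigma$ meets $Z$.
Their ends divide $\sigma$ into at most three subpaths, each of which lies on a $Z$-ear.
In either case, some subpath $\sigma'$ with at least a third of the length of $\sigma$ lies on a $Z$-ear.

Let $H'$ arise from $H$ by deleting the inner vertices of all the paths $\sigma'$.
By Menger's theorem, it suffices to show that $\abs Y\ge2\abs\Sigma$
for every set $Y$ that separates the ends of these paths from $Z$ in $H'$.
Let $N_\sigma$ be the set of vertices at distance at most $R/4$ from $\sigma$; these sets are disjoint.
Call $\sigma$ \emph{poor} if $\abs{Y\cap N_\sigma}\le1$,
and reserve two vertices of $Y\cap N_\sigma$ for every other $\sigma\in\Sigma$.
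Let $U$ be the set of vertices that can be reached in $H'-Y$ from an end of $\sigma'$ for some poor $\sigma$.
Then $U$ avoids $Z$.
Let $n$ be the number of cells that meet $U$,
and let $p$ be the number of strands of $\Sigma$ at distance at most $R/3$ from $U$.

If $\sigma$ is poor, then one of the two disjoint paths from the ends of $\sigma'$ to $Z$ along its $Z$-ear avoids $Y\cap N_\sigma$.
This path stays in $U$ until it leaves $N_\sigma$, and it must leave $N_\sigma$ in order to reach $Z$.
In particular, all poor strands are counted by $p$.
If $\sigma$ is counted but not poor,
then $U$ contains a path from distance at least $R$ to distance at most $R/3$ from $\sigma$.
In both cases $U$ meets at least $R/10$ cells at distance less than $R/2$ from $\sigma$.
Therefore $p\le10n/R$.

By Assertion~\ref{a:expand}, at least $\gamma n/(2D)$ of the $n$ cells lie in a unit,
or are adjacent to a cell that lies in a unit or avoids $U$.
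Each such cell is within distance $s+1$ of $Y$ or of a strand of $\Sigma$.
Indeed, a unit that does not survive meets a strand, and a surviving unit contains a vertex of $Z$;
moreover, a connected set that is split by $U$ meets $Y$ or a strand.
Consequently, for some $\alpha>0$ that does not depend on $R$,
at least $\alpha n-p$ vertices of $Y$ are within distance $s+1$ of $U$.
At most $2p$ of them are reserved.
For $R\ge50/\alpha$, this leaves at least $\alpha n-3p\ge2p$ vertices of $Y$ that are not reserved.
Hence $\abs Y\ge2\abs\Sigma$, which proves the assertion.

\bigskip

\noindent It remains to concatenate these ears so that all their ends lie on walls.
A connected thin set contains at most one of the ears, and every other ear that meets it uses an edge leaving it.
By Assertion~\ref{a:cells}, each unit therefore meets a bounded number of ears.
If an ear has both ends on the tree of the same unit,
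extend its two ends away from each other along this tree and across two fixed edges;
this is possible by the minimality of the tree.
The ear then ends on the trees of two different neighbours.
An ear \emph{touches} the at most three units in which it has a vertex of $Z$.
Keeping total length $\Omega(M)$, we pass to a subfamily
in which units touched by different ears are distinct and have no common neighbour.
These ears are disjoint.
A unit of type II that contains an end of one of them is a \emph{port}; it contains exactly one end.

Every surviving unit of type II has at least $k/3$ surviving untouched neighbours.
Colour the surviving untouched units of type II independently at random with $14r$ colours.
The probability that a given surviving unit of type II has fewer than $k/(100r)$ neighbours of some colour
is exponentially small in $k$,
and this event is independent of all but at most $k^2$ others.
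By the Lov\'asz local lemma, there is a colouring in which none of these events occurs.
Divide the colours into $14$ \emph{batches} of $r$ colours each.

Consider a monochromatic component of one of the minors, with $n$ units.
Let $J$ be the union of their trees and of the fixed edges between them.
Apply Lemma~\ref{lem:wall} to $J$ with $\xi=1/(400r)$ and with one vertex from each tree.
In case (b), the units whose trees avoid $Y$ would span at least $nk/(200r)-\xi nk=\xi nk$ edges of the minor,
although each of them has at most $3w/\xi$ neighbours among them.
This is impossible for large $k$.
Hence $J$ contains an anchored wall $W$.
Select one of its $1400$ subwalls from (W1) at random, say $W'$.
The component of $J-V(W')$ that contains $W-V(W')$ is a \emph{hub}.
Fix one edge from the hub to $W'$, its \emph{stub}.

For each port and each colour, specify in advance one fixed edge from the port to a unit of this colour.
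It fails to end in a hub with probability at most $1/1400$.
Call a port \emph{good} if, in each batch, at least $r/2$ of its specified edges end in hubs.
By Markov's inequality, a port is good with probability at least $49/50$.
We fix the subwalls so that the ears all of whose ports are good have total length $\Omega(M)$,
and we discard the other ears and their ports.
Let $\cW$ consist of the selected subwalls and of the subwalls fixed in the units of type I.
By Assertion~\ref{a:joined}, it is $\Lambda$-joined.

\begin{assertion}\label{a:pair}
For every batch and every set $S$ of ports, there are disjoint paths through the hubs of this batch
such that each port of $S$ is an end of exactly one path,
and each path joins two ports of $S$ or leads from a port of $S$ along a stub to a wall.
\end{assertion}
Form an auxiliary graph from the hubs of the batch,
the ports of $S$ regarded as single vertices, and the specified edges between them.
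Add a clique of order $\abs S+1$ that is completely joined to the ends of the stubs in these hubs.
If $\abs S$ is odd, add one vertex of the clique to $S$.
It suffices to find $\abs S/2$ disjoint non-trivial paths with ends in $S$,
since we can then stop each path where it enters the clique and use the stub instead.

We apply (B).
A set $Y$ that contains the clique gives a value of at least $\abs S/2$.
For any other $Y$, consider a component of the rest that contains a port but no vertex of the clique.
It has a neighbour in $Y$ in each of at least $r/2$ hubs.
A vertex of a hub has at most $4t$ neighbours outside the clique,
so there are at most $8t\abs Y/r\le\abs Y$ such components.
Thus at most $\abs Y+1$ components meet $S$,
and the value in (B) is at least
\[
\abs Y+\tfrac12\bigl(\abs S-\abs Y-(\abs Y+1)\bigr)=\tfrac12(\abs S-1).
\]
It is an integer and $\abs S$ is even, so the assertion follows.

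\bigskip

\noindent We refer to an application of Assertion~\ref{a:pair} as \emph{pairing} the ports of $S$.
Each batch will be used only once, so paths from different steps meet only inside ports.
Merging in rounds, as we now do, is a familiar device~\cite{fgm,mz}; here a bounded number of rounds suffices.

Choose one port of every ear that has two ports, and pair the chosen ports using batch $1$.
Pair all other ports using batch $2$.
Inside the tree of each port, join the new path to the end of the ear.
The ears are now contained in an ear system $\cE_0$ of $\cW$ and some cycles, all of them disjoint.
Each cycle contains at least two ears, so it passes through at least four ports.
Declare four of them \emph{available}.
Each available port will be used at most once more,
and a path arriving there will be continued inside its tree up to the cycle.
Different ports give different vertices of the cycle.

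Using batch $3$, pair one available port of each cycle.
Cycles that are thereby joined to a wall are set aside.
The others form \emph{clusters} of two cycles,
and the three unused available ports of the shorter cycle of a cluster are called \emph{active}.
Using each of the batches $4,\ldots,12$ in turn, pair one active port of each cluster.
Set aside the clusters that are joined to a wall, and merge the other clusters in pairs.
Each round changes the number $a$ of unused active ports in a cluster to $2a-2$,
so in the end every remaining cluster has $514$ of them.

Next form an auxiliary graph from the hubs and stubs of batch $13$,
$400$ unused active ports of each remaining cluster regarded as single vertices,
and the specified edges between these ports and hubs.
Give capacity $1/r$ to the edges at ports and $1/(4t)$ to all other edges.
The load is at most $1$.
Consider the family that consists of the sets of $400$ ports
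and of one further set, the set of ends of the stubs on the walls.
It is $200$-tied.
Indeed, a cut that splits its union but no member separates some cluster from the ends of the stubs.
The edges at the ports of this cluster have total capacity at least $200$.
Those entering a given hub have total capacity at most $400/r=1/(4t)$,
and the cut contains either all of them or an edge of this hub or its stub.
By Lemma~\ref{lem:connector}, the family has a $1$-connector, and we add its paths.
Finally, every cycle that has received an odd number of paths has an unused available port.
We pair one such port of each of these cycles using batch $14$.

Regard each cycle as a vertex, all walls together as one vertex $z$,
and the paths from batches $3,\ldots,14$ as edges.
This multigraph is connected, and every vertex other than $z$ has degree $2$ or $4$.
Apply Lemma~\ref{lem:euler} at each of these vertices, with the order given by the cycle,
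and realize the pairing by disjoint arcs of the cycle.
At a vertex of degree $2$, use the longer arc.
The multigraph stays connected, so we obtain disjoint paths that begin and end with stubs.
No stub is used twice.
Hence these paths and $\cE_0$ form an ear system of $\cW$.
The cycles set aside after batch $3$ and the longer cycles of the initial clusters have degree $2$.
So this ear system contains at least a quarter of the total length of the cycles,
and its total length is $\Omega(M)$.
Proposition~\ref{prop:walls} completes the proof.
\end{proof}

\bigskip

\noindent We proceed to our main results.
Both proofs obtain their chains in the same way, which we describe first.
Let $t$ be as in Proposition~\ref{prop:chains}.
Let $\mu$ be a probability distribution on a family of pairwise intersecting paths or cycles of $G$, the \emph{members},
such that every vertex lies on the random member with probability at most $\epsilon$.
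Put $\beta=800t\epsilon$ and $\eta=3(2t+1)^2\beta$,
and suppose that $\epsilon$ is so small that $\beta\le1/(100t)$ and $\eta\le1/4$.
Let $x(e)$ be the probability that the random member contains the edge $e$.
This capacity has load at most $2\epsilon$.

Call a vertex set \emph{barren} if it contains no member.
Of two disjoint sets, at least one is barren.
The random member meets a barren set $U$ with probability at most $x(U)$.
Since a set containing a member meets all members, it follows that
\begin{equation}\label{e:barren}
\text{a union of barren sets $U_i$ with $\textstyle\sum_ix(U_i)<1$ is barren.}
\end{equation}
Call a barren set $U$ \emph{small} if $x(U)<\beta$.
Singletons are small, and members are not contained in small sets.
Going along each member, cut off minimal subpaths that are not contained in a small set as long as possible,
and append what is left to the last one.
The resulting subpaths are the \emph{sections} of the member.
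Each is covered by three small sets, so by~\eqref{e:barren} every member has at least $1/(3\beta)\ge33t$ sections.
Moreover,
\begin{equation}\label{e:section}
\text{$x(U)\ge\beta$ for every barren set $U$ that contains a section.}
\end{equation}
Any $2t+1$ consecutive sections of a member $P$, taken cyclically if $P$ is a cycle, form a $t$-chain.
We give it \emph{mass} $\mu(P)$, and we regard chains from different members as different.

\begin{lemma}\label{lem:greedy}
Every family of such chains, with masses $\mu_i$ and centres of order $m_i$,
contains at least $\sum_i\mu_i/\eta$ disjoint chains
whose centres have at least $\sum_i\mu_im_i/\eta$ vertices in total.
\end{lemma}
\begin{proof}
A section that meets a small set $U$ contains an edge of $\delta(U)$.
So the expected number of sections of the random member that meet $U$ is less than $\beta$.
A chain is covered by $3(2t+1)$ small sets, and a section lies in at most $2t+1$ chains of its member.
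Hence the chains that meet a given chain have total mass at most $\eta$.
Go through the chains in order of non-increasing $m_i$, and keep each one that is disjoint from those kept before.
Every chain meets a kept chain whose centre is at least as large as its own, and both bounds follow.
\end{proof}

\begin{theorem}\label{thm:cycles}
There is an absolute constant $\gamma_3>0$ with the following property.
If a random member of a family of pairwise intersecting cycles of a graph $G$ has expected length $\ell$
and contains each vertex with probability at most $\epsilon$,
then $G$ has a cycle of length at least $\gamma_3\ell/\epsilon$.
\end{theorem}
\begin{proof}
Some member has length at least $\ell$, so we may assume that $\epsilon$ is as small as required above.
Every section of a member is the centre of one of its chains.
By Lemma~\ref{lem:greedy}, there are at least $t$ disjoint chains whose centres have at least $\ell/\eta$ vertices in total.
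If $U$ contains one section and avoids another,
then~\eqref{e:section}, applied to $U$ or to its complement, gives $x(U)\ge\beta$.
Thus Proposition~\ref{prop:chains} applies to the capacity $x/(2\epsilon)$
and gives a cycle of length at least $\gamma_2\ell/\eta$.
Since $\eta$ is a constant multiple of $\epsilon$, this proves the theorem.
\end{proof}

\noindent For paths an additional argument is needed,
because almost all of the length of a path may lie in its first and last sections.

\begin{theorem}\label{thm:main}
There is an absolute constant $\theta$ such that
$\lpt^*(G)\le\theta$ for every connected graph $G$
and $\lct^*(G)\le\theta$ for every $2$-connected graph $G$.
\end{theorem}
\begin{proof}
Applied to longest cycles, Theorem~\ref{thm:cycles} gives $\epsilon\ge\gamma_3$.
By duality, $\lct^*(G)\le1/\gamma_3$.

Now let $G$ be connected, and suppose that $\mu$ is a distribution on its longest paths as above,
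where $\epsilon$ is a constant so small that also $\eta<\gamma_2/8$.
By duality, it suffices to derive a contradiction.
The \emph{core} of a member is what remains when its first $t+1$ and its last $t+1$ sections are deleted.
Let $m$ be the largest integer such that the core of the random member has order at least $m$ with probability at least $1/2$.
Fix a member $P$ whose core $Q$ has order exactly $m$.
Let $u$ and $v$ be the ends of $Q$, and let $T=V(P)\setminus V(Q)$.
We shall find a path from $u$ to $v$ in $G-T$ with more than $m$ vertices.
Substituting it for $Q$ gives a path longer than $P$, which is the desired contradiction.

The set $T$ is covered by $6(t+1)$ small sets.
By~\eqref{e:barren}, there is a barren set $U_0\supseteq T$ with $x(U_0)\le1/8$.
Choose it with $x(U_0)$ minimum.
For $U\subseteq V(G)\setminus U_0$, let $x_0(U)$ be the capacity of the edges leaving $U$ in $G-U_0$.
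We claim that
\begin{equation}\label{e:half}
\text{$x_0(U)\ge\beta/2$ for every barren set $U\subseteq V(G)\setminus U_0$ that contains a section.}
\end{equation}
Otherwise $x(U)\le x(U_0)+\beta/2$, so $U_0\cup U$ is barren by~\eqref{e:barren}.
By~\eqref{e:section}, the edges between $U$ and $U_0$ have total capacity more than $\beta/2$.
Hence $x(U_0\cup U)<x(U_0)$, contrary to the choice of $U_0$.

Let $G_1$ be the graph $G-T$ with the edge $uv$ added if it is absent,
and let $B$ be the block of $G_1$ that contains the cycle $Q+uv$.
A member that avoids $U_0$ meets $P$, hence $Q$, and hence $B$.
If $F$ is a component of $G_1-V(B)$, then $V(F)\setminus U_0$ is therefore barren.
Moreover, $F$ has at most one neighbour in $B$, so $x_0(V(F)\setminus U_0)\le2\epsilon<\beta/2$.
By~\eqref{e:half}, every section that avoids $U_0$ meets $B$.
Consequently, all sections of a member that avoids $U_0$, except possibly the first and the last,
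lie in the graph $G'=G[V(B)\setminus U_0]$.

Consider a partition of $V(G')$ into two sets that both contain a section.
Add each set $V(F)\setminus U_0$ to the side of the neighbour of $F$ in $G'$, or to either side if there is none.
This gives a partition of $V(G)\setminus U_0$ with the same edges between its sides.
One of the sides is barren, so by~\eqref{e:half} these edges have total capacity at least $\beta/2$.
Thus $x/(2\epsilon)$ satisfies the hypothesis of Proposition~\ref{prop:chains} in $G'$.

With probability at least $1/2-1/8>1/4$, the random member avoids $U_0$ and has a core of order at least $m$.
The chains of these members whose centres lie in their cores are contained in $G'$.
By Lemma~\ref{lem:greedy}, there are at least $t$ disjoint chains among them
whose centres have at least $m/(4\eta)$ vertices in total.
By Proposition~\ref{prop:chains}, the graph $G'$ has a cycle $C$ of length at least $\gamma_2m/(4\eta)>2m$.
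Since $B$ is $2$-connected, it contains two disjoint paths from $\{u,v\}$ to $C$, and neither uses the edge $uv$.
Together with the longer arc of $C$ between their ends,
they form a path from $u$ to $v$ in $G-T$ with more than $m$ vertices.
\end{proof}

\noindent We close with two consequences.
Rautenbach and Sereni~\cite{rs} showed that a connected graph of order $n$ with $k$ longest paths
satisfies $\lpt(G)\le k/\alpha+\sqrt{\alpha n}$ for every $\alpha\ge2$.
Theorem~\ref{thm:main} makes the dependence on $k$ logarithmic and removes the dependence on $n$.

\begin{corollary}
Among any $k\ge1$ longest paths of a connected graph, at least $k/\theta$ have a common vertex,
and some set of at most $1+\theta\ln k$ vertices meets all $k$ of them.
The same holds for longest cycles of a $2$-connected graph.
\end{corollary}
\begin{proof}
The first statement is the dual form of Theorem~\ref{thm:main} for the uniform distribution.
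If we repeatedly choose a vertex on as many of the remaining paths or cycles as possible,
then at most $k(1-1/\theta)^j$ of them remain after $j$ steps.
This is less than $1$ for $j>\theta\ln k$.
\end{proof}

\noindent Connected vertex-transitive graphs of order at least $3$ are $2$-connected,
so the case of a single orbit in our last result is the linear bound of Ma and Zhao~\cite{mz}.

\begin{corollary}
Every longest cycle of a $2$-connected graph, and every longest path of a connected graph,
contains at least a fraction $1/\theta$ of the vertices of some orbit of the automorphism group.
\end{corollary}
\begin{proof}
By averaging over the automorphism group, we obtain an optimal fractional transversal
that has a constant value $f_O$ on each orbit $O$.
A longest cycle or path $P$ satisfies $\sum_Of_O\abs{V(P)\cap O}\ge1$,
whereas $\sum_Of_O\abs O\le\theta$.
Hence $\abs{V(P)\cap O}\ge\abs O/\theta$ for some $O$.
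\end{proof}

\end{document}
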